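# Sharp prediction bounds for total variation regularization with hidden layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study least squares with a penalty on the path norm of a ReLU network with $L$ hidden layers and unrestricted width. On the line, this penalty is equivalent to second order total variation. In dimension $d\ge3$ we determine, for every $L$ and up to logarithmic factors, the metric entropy of its unit ball and the rate at which its balls approximate Hölder functions. Both are governed by the exponent $\beta_1=(d+3)/2$, $\beta_{L+1}=d/2+2-d/\beta_L$. Hence each additional layer strictly enlarges the function space, and a conjecture of Yang and Zhou is false. At every depth the estimator is minimax up to logarithms for Hölder smoothness below $\beta_L$. For signals that depend on $r<d$ linear forms, $r\ne2$, we find its exact rate under optimal tuning, which is slower than minimax at every fixed depth. With depth of order $\log\log n$ and one universal tuning parameter, it attains the minimax rate up to logarithms for all $r\ge5$ and all smoothness up to $r/2$.

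## 1 Introduction

Least squares with a higher order total variation penalty goes back to Mammen and van de Geer (1997). Ortelli and van de Geer (2021) proved oracle inequalities for its discrete version, trend filtering, and pointed to higher dimensions as a next step.

Penalizing the total variation of a derivative amounts to an $\ell_1$-penalty on the coefficients of the hinge functions $(x-b)_+$. In several variables one can take hinges of affine functions, then hinges of the functions so obtained, and so on. This gives a sequence of convex penalties. We determine how large their unit balls are and how well the resulting estimators predict.

Let $\Omega_d=[-1,1]^d$, and let $\mathcal B_0$ be the set of affine functions bounded by 1 on $\Omega_d$. For $L\ge1$ define
$$\mathcal B_L:=\overline{\operatorname{absconv}}\,\{g_+:g\in\mathcal B_{L-1}\},\qquad \|f\|_{(L)}:=\inf\{M>0:f\in M\mathcal B_L\},$$
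where the closure is in the supremum norm. Thus $\mathcal B_L$ is the closure of the set of ReLU networks with $L$ hidden layers, any widths, and path norm at most 1. For $d=1$ and every $L\ge1$, the norm $\|f\|_{(L)}$ is equivalent to $\|f\|_\infty+\mathrm{TV}(f')$; see Lemmas 2.1 and 2.5.

We observe $Y_i=f^0(X_i)+\epsilon_i$, $i=1,\dots,n$. The $X_i$ are i.i.d. with law $P$ on $\Omega_d$, and the errors are i.i.d. $\mathcal N(0,1)$, independent of the design. With $\|v\|_n^2:=\sum_iv_i^2/n$, the estimator is
$$\hat f=\hat f_\lambda\in\arg\min_f\Big\{\|Y-f\|_n^2+2\lambda\|f\|_{(L)}\Big\}.\tag{1}$$
A minimizer exists because $\mathcal B_L$ is compact. By Carathéodory's theorem, applied layer by layer, it can be taken to be a finite network.

### 1.1 Related work

For univariate adaptive bounds we refer to Tibshirani (2014), Guntuboyina et al. (2020) and Ortelli and van de Geer (2021).

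The case $L=1$ is well understood. Its link with total variation is due to Savarese et al. (2019) and Ongie et al. (2020). Bach (2017) obtained approximation rates, and risk bounds for signals depending on few linear forms. The entropy exponent is $2d/(d+3)$ (Siegel and Xu, 2024; Siegel, 2023), and minimax rates are in Parhi and Nowak (2023) and Yang and Zhou (2024). These papers contain the case $L=1$ of Theorem 1.1 and Corollary 1.4 below.

For $L\ge2$ the norm was studied by Neyshabur et al. (2015) and E and Wojtowytsch (2020). The available entropy bounds at radius $t$ are of order $t^{-2}$, whatever the dimension (Barron and Klusowski, 2019). For approximating $\alpha$-Hölder functions with norm at most $M$, Jiao et al. (2023) proved the lower bound $M^{-2\alpha/(d-2\alpha)}$ for $\alpha<d/2$. Yang and Zhou (2023) proved the upper bound $M^{-2\alpha/(d+3-2\alpha)}$, which one hidden layer already attains, and conjectured that it is optimal at every fixed depth. Their regression rate for deep norm-constrained networks is $n^{-2\alpha/(2\alpha+d+3)}$, up to a logarithm. Norm separations between one and two hidden layers are in Ongie et al. (2020) and Parkinson et al. (2024). We know of no earlier determination of the entropy or approximation exponent for $L\ge2$ and $d\ge2$.

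Deep networks are known to adapt to low-dimensional structure when their size is controlled (Bauer and Kohler, 2019; Schmidt-Hieber, 2020). Zhang and Wang (2023) obtain nearly minimax rates with parallel subnetworks of fixed size, for which weight decay becomes a nonconvex sparsity penalty. In (1), by contrast, only a norm is controlled.

Several of our ingredients are classical. Lemma 2.1(iii) is the embedding of Bach (2017) and Mao et al. (2024). Lemma 2.2 is the dual form of Khintchine's inequality. Writing a network as a difference of convex functions is standard (Zhang et al., 2018). Lemma 2.6 combines the approximation argument of Dudley (1974) with a minimax version of the low-crossing partitions of Chazelle and Welzl (1989), a technique used for $L=1$ by Matoušek (1996). The new steps are the two matching recursions in Propositions 2.3 and 2.7.

### 1.2 Organization of the paper

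Subsection 1.3 states the results. Section 2 bounds the unit ball from inside and from outside. Section 3 applies these bounds to the estimator, and Section 4 concludes. The appendix contains the proofs of the auxiliary lemmas.

### 1.3 Main results

Define
$$\beta_1(d):=\frac{d+3}2,\qquad \beta_{L+1}(d):=\frac d2+2-\frac d{\beta_L(d)}.\tag{2}$$
The recursion is increasing and has fixed points $2$ and $d/2$. Hence $\beta_L(1)=2$, and for $d\ge2$ the sequence decreases strictly to $\max(2,d/2)$. Moreover,
$$\beta_2(d)=\frac d2+\frac6{d+3},\qquad 0<\beta_L(d)-\frac d2\le\frac32\Big(\frac4d\Big)^{L-1}.\tag{3}$$

Let $H(t,\mathcal G)$ be the logarithm of the least number of supremum-norm balls of radius $t$, centered in $\mathcal G$, that cover $\mathcal G$. Let $H_2$ be the same quantity for $\|\cdot\|_2$, the root mean square under the uniform law on $\Omega_d$. Let $\mathcal H(\alpha,d)$ be the unit ball of the Hölder space $C^\alpha(\mathbb R^d)$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d,L,\alpha,r$ and may change from line to line.

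**Theorem 1.1 (Entropy and approximation at every depth).** *Suppose that $d\ne2$ or $L=1$, and write $\beta=\beta_L(d)$.*

*(a) For all sufficiently small $t>0$,*
$$c\,t^{-d/\beta}\le H_2(t,\mathcal B_L)\le H(t,\mathcal B_L)\le C\,t^{-d/\beta}\log^C(1/t).$$

*(b) For $0<\alpha<\beta$, $q\in\{2,\infty\}$ and all sufficiently large $M$,*
$$\frac{M^{-\alpha/(\beta-\alpha)}}{\log^CM}\le\sup_{g\in\mathcal H(\alpha,d)}\ \inf_{\|f\|_{(L)}\le M}\|g-f\|_q\le C\,M^{-\alpha/(\beta-\alpha)}.$$

*The lower bound in (a) and the upper bound in (b) also hold for $d=2$ and every $L$.*

The constraint used by Yang and Zhou (2023), a product of maximal row sums, defines the same networks after rescaling the units. So their conjecture fails whenever $d\ge2$ and $L\ge2$.

**Corollary 1.2 (Depth hierarchy).** *Let $d\ge3$, $L\ge1$ and $\beta_{L+1}(d)<\alpha<\beta_L(d)$. Then $\|g\|_{(L+1)}<\infty$ for every $g\in C^\alpha$, while $\|g\|_{(L)}=\infty$ for some $g\in C^\alpha$.*

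**Remark 1.1.** For two hidden layers, Theorem 1.1 also holds with the path norm replaced by the product of the Frobenius norms of the weight matrices. This is the quantity controlled by ordinary weight decay. See Appendix A.3.

For prediction we consider signals that depend on $r$ unknown linear forms:
$$\mathcal H(\alpha,r,d):=\{g\circ A:\ g\in\mathcal H(\alpha,r),\ A:\Omega_d\to\Omega_r\text{ affine}\}.$$
For fixed $d\ge r$ the minimax rate over this class is $n^{-2\alpha/(2\alpha+r)}$. We write $[f]_b$ for $f$ clipped to $[-b,b]$, and $\|\cdot\|_P$ for the root mean square under $P$.

**Theorem 1.3 (Exact rates at fixed depth).** *Suppose that $d\ne2$ or $L=1$. Let $1\le r\le d$ and $0<\alpha<\beta_L(r)$, and put*
$$d^*:=d\,\frac{\beta_L(r)}{\beta_L(d)},\qquad \rho_n:=n^{-\frac{2\alpha}{2\alpha+d^*}}.$$

*(a) There is a deterministic choice $\lambda=\lambda_n$ such that for large $n$, every $P$ and every $f^0\in\mathcal H(\alpha,r,d)$, with probability at least $1-2/n$,*
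$$\|\hat f-f^0\|_n^2+\|[\hat f]_1-f^0\|_P^2\le\rho_n\log^Cn.$$

*(b) Suppose in addition that $r\ne2$ or $L=1$, and let $P$ be uniform. There are signals $f^0=f_n^0\in\mathcal H(\alpha,r,d)$ such that, with probability tending to one,*
$$\inf_{\lambda>0}\|\hat f_\lambda-f^0\|_n^2\ge\rho_n\log^{-C}n.$$

Part (b) covers every data-dependent choice of $\lambda$. Taking $r=d$ in part (a) gives the following.

**Corollary 1.4.** *For $d\ge3$, every $L$ and $\alpha<\beta_L(d)$, the estimator attains the minimax rate $n^{-2\alpha/(2\alpha+d)}$ over $\mathcal H(\alpha,d)$, up to a logarithmic factor.*

**Remark 1.2.** Put $p_L(d):=d/\beta_L(d)\in(0,2)$. Then (2) reads
$$1/p_{L+1}=1/2+(2-p_L)/d.\tag{4}$$
By induction, $p_L(d)$ is strictly increasing in $d$. Hence $d^*=r\,p_L(d)/p_L(r)>r$ whenever $r<d$, so no fixed depth adapts fully.

For $L=1$ we have $d^*=d(r+3)/(d+3)$. For $d\ge4$ we have $d^*\to\max(r,4)$ as $L\to\infty$. For example, with $d=100$ and $r=6$, the first three depths give $d^*\approx8.74,\ 7.32,\ 6.73$. For $r=1$ and $d\ge3$, on the other hand, each additional layer makes the rate worse.

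The gap between $d^*$ and $r$ closes geometrically fast for $r\ge5$, so a slowly growing depth removes it.

**Theorem 1.5 (Adaptation with a universal tuning parameter).** *Let $n\ge16$ and $\log(2d)\le n$, and take*
$$L=\lceil5\log\log n\rceil,\qquad\lambda=2^{L+2}\sqrt{\log((2d+2)n)/n}.$$
*For all $r\ge5$ and $0<\alpha\le r/2$ there is a constant $C$, depending only on $r$ and $\alpha$, with the following property. For every $P$ and every $f^0\in\mathcal H(\alpha,r,d)$, with probability at least $1-2/n$,*
$$\|\hat f-f^0\|_n^2+\|[\hat f]_1-f^0\|_P^2\le C(\log n)^C\Big(\frac{\log(2d)}n\Big)^{\frac{2\alpha}{2\alpha+r}}.$$

Neither $L$ nor $\lambda$ depends on $\alpha$, $r$ or $A$.

## 2 Bounds for the unit ball

### 2.1 Some elementary properties

Functions in $\mathcal B_L$ are bounded by 1 and are 1-Lipschitz with respect to $|\cdot|_\infty$. Also $1\in\mathcal B_L$, and since $f=f_+-(-f)_+$,
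$$\|f_+\|_{(L+1)}\le\|f\|_{(L)},\qquad\|f\|_{(L+1)}\le2\|f\|_{(L)}.$$
By induction on $L$, any affine map $A$ from one cube into another satisfies
$$\|g\circ A\|_{(L)}\le\|g\|_{(L)}.\tag{5}$$

**Lemma 2.1.** *The following hold with $C$ depending only on $d$.*

*(i) If $|g|\le T$ and $u'$ is absolutely continuous on $[-T,T]$, then*
$$\|u\circ g\|_{(L+1)}\le|u(-T)|+(\|g\|_{(L)}+T)\Big(|u'(-T)|+\int_{-T}^T|u''|\Big).$$

*(ii) If $|g_0|,\dots,|g_d|\le1$, then $\|g_0g_1\cdots g_d\|_{(L+1)}\le C\big(1+\sum_\nu\|g_\nu\|_{(L)}\big)$.*

*(iii) If $F\in C^{d+2}(\mathbb R^d)$ has compact support, then $\|F\|_{(1)}\le C\|F\|_{W^{(d+3)/2,2}(\mathbb R^d)}$.*

*Proof.* See Appendix A.1. ∎

The point of (ii) is that, at the price of one layer, the norms of the factors add instead of multiplying.

### 2.2 Interpolating arrays of coefficients

Let $\varepsilon_{\nu,m}$, $1\le\nu\le d$, $m\in\mathbb Z$, be independent random signs. For $i\in\mathbb Z^d$ put $\varepsilon_i:=\prod_\nu\varepsilon_{\nu,i_\nu}$.

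**Lemma 2.2.** *Let $I\subset\mathbb Z^d$ be finite and $c\in\mathbb R^I$. There is a random variable $G$ with $|G|\le3^d|c|_2$ and $\mathbb E[G\varepsilon_i]=c_i$ for all $i\in I$.*

*Proof.* The $\varepsilon_i$ are orthonormal. For $Z=\sum_ia_i\varepsilon_i$, the inequality of Bonami (1970) gives $\mathbb EZ^4\le9^d|a|_2^4$. By Hölder's inequality, $\mathbb E|Z|\ge3^{-d}|a|_2$. So the functional $Z\mapsto\sum_ia_ic_i$ has norm at most $3^d|c|_2$ on a subspace of the integrable random variables. Extend it by the Hahn–Banach theorem. ∎

Call $b:\mathbb R\to\mathbb R$ a *profile* if it is supported in $[-R,R]$ and its derivatives of orders $0,\dots,d+2$ are continuous and bounded by $R$. We fix $R=R(d)\ge2$ so large that the following are profiles:

- a Daubechies scaling function and wavelet of class $C^{d+2}$;
- a smooth function $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$;
- the function $\chi(4\,\cdot)$.

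For $\Lambda>0$, let $\mathcal A(\Lambda)$ consist of all functions
$$f=\sum_{i\in\mathbb Z^d}c_iB_i,\qquad B_i(x)=\prod_{\nu=1}^db_\nu(\Lambda x_\nu-i_\nu),\qquad|c_i|\le1,$$
where $b_1,\dots,b_d$ are profiles. These functions are bounded by a constant depending only on $d$.

**Proposition 2.3.** *There is $C=C(d)$ such that $\|f\|_{(L)}\le C^L\max(\Lambda,1)^{\beta_L(d)}$ for all $L\ge1$, $\Lambda>0$ and $f\in\mathcal A(\Lambda)$.*

*Proof.* Let $a_L(\Lambda):=\sup_{f\in\mathcal A(\Lambda)}\|f\|_{(L)}$.

For $L=1$, apply Lemma 2.1(iii) to $F(x)=f(x)\prod_\nu\chi(x_\nu)$. Its derivatives of order $j\le d+2$ are bounded by $C\max(\Lambda,1)^j$. Interpolation of Sobolev norms gives the claim.

Suppose the claim holds for $L$. For $\Lambda\le1$ use $a_{L+1}\le2a_L$. For $\Lambda>1$ put
$$\Lambda':=\Lambda^{2/\beta_L}/(2R).$$
Since $\beta_L\ge2$, we have $\Lambda'\le\Lambda/(2R)$. By the induction hypothesis, $a_L(\Lambda')\le C^L\Lambda^2$.

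On $\Omega_d$ only the indices in $I:=\{i:|i|_\infty\le\Lambda+R\}$ matter. Split $I$ into the blocks
$$I_j:=\{i\in I:\Lambda'i/\Lambda\in j+[-\tfrac12,\tfrac12)^d\},\qquad j\in\mathbb Z^d.$$
Each block has at most $K:=(2\Lambda/\Lambda')^d$ elements. Put $\chi_j(x):=\prod_\nu\chi(\Lambda'x_\nu-j_\nu)$. If $i\in I_j$ and $B_i(x)\ne0$, then $|\Lambda'x-j|_\infty\le R\Lambda'/\Lambda+1/2\le1$. Therefore $\chi_jB_i=B_i$ for $i\in I_j$.

By Lemma 2.2 there are random variables $G_j$ such that
$$|G_j|\le3^d\sqrt K,\qquad\mathbb E[G_j\varepsilon_i]=c_i1\{i\in I_j\}\quad(i\in I).$$
Define the random functions
$$g:=\sum_jG_j\chi_j,\qquad\psi_\nu(x):=\sum_{|m|\le\Lambda+R}\varepsilon_{\nu,m}\,b_\nu(\Lambda x_\nu-m).$$
Then $\psi_1\cdots\psi_d=\sum_{i\in I}\varepsilon_iB_i$. Hence, on $\Omega_d$,
$$\mathbb E[g\,\psi_1\cdots\psi_d]=\sum_j\chi_j\sum_{i\in I_j}c_iB_i=f.\tag{6}$$

The function $g/(3^d\sqrt K)$ belongs to $\mathcal A(\Lambda')$. Each $\psi_\nu$ is a bounded function of one coordinate, with first and second derivatives of order at most $\Lambda^2$. By Lemma 2.1(i), $\|\psi_\nu\|_{(1)}$ is of order at most $\Lambda^2$, so $\|\psi_\nu\|_{(L)}$ is of order at most $2^L\Lambda^2$.

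Apply Lemma 2.1(ii) to each product in (6) and use convexity of the norm. For constants $C_1,C_2$ depending only on $d$, and $C\ge2$,
$$a_{L+1}(\Lambda)\le C_1\sqrt K\,\big(a_L(\Lambda')+2^L\Lambda^2\big)\le C_2\,C^L\Lambda^{d/2-d/\beta_L+2}.$$
The exponent is $\beta_{L+1}$. Choosing $C\ge C_2$ closes the induction. ∎

**Corollary 2.4.** *Let $0<\alpha\le d+2$, $g\in\mathcal H(\alpha,d)$ and $\Lambda\ge1$. There is a function $g_\Lambda$ such that, for all $L\ge1$ and with $C=C(d,\alpha)$,*
$$\|g-g_\Lambda\|_\infty\le C\Lambda^{-\alpha},\qquad\|g_\Lambda\|_{(L)}\le C^L\sum_{m\ge0:\,2^m\le\Lambda}2^{m(\beta_L(d)-\alpha)}.$$

*Proof.* Expand $g$ in the tensor product wavelet basis. By the standard coefficient bound for Hölder functions, level $m$ is a sum of at most $2^d$ elements of $C2^{-m\alpha}\mathcal A(2^m)$. Keep the levels with $2^m\le\Lambda$. ∎

### 2.3 Second order variation and entropy

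Let $\mathcal U$ be the set of convex functions on $\Omega_d$ that are 1-Lipschitz with respect to $|\cdot|_\infty$. The next lemma says that hidden layers cannot build up second order total variation.

**Lemma 2.5.** *For every $L$, $\mathcal B_L\subset\mathcal U-\mathcal U$.*

*Proof.* The set $\mathcal U-\mathcal U$ contains $\mathcal B_0$ and is convex and symmetric. It is closed by the Arzelà–Ascoli theorem. It is stable under taking positive parts, because $(u-v)_+=\max(u,v)-v$. ∎

For any set of points we now construct a noise vector that is large in most coordinates, but nearly orthogonal to each function of small second order variation.

**Lemma 2.6.** *Let $x_1,\dots,x_m\in\Omega_d$ with $m\ge2(d+1)$, and put $\tau:=m^{-2/d}$. There is a centered Gaussian vector $\xi\in\mathbb R^m$ with $cm\le\mathbb E|\xi|_1\le m$ such that $\xi(f):=\sum_i\xi_if(x_i)$ satisfies*
$$\mathbb E\,\xi(f)^2\le Cm\,\min(\|f\|_\infty,\sqrt\tau)\,\min(\|f\|_\infty,\tau)\qquad\text{for all }f\in2(\mathcal U-\mathcal U).$$

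*Proof.* See Appendix A.2. ∎

A class *$t$-shatters* $x_1,\dots,x_m$ if there are levels $y_i$ such that, for every sign vector $q$, some member $f$ satisfies $q_i(f(x_i)-y_i)\ge t$ for all $i$. Let $D(t)$ be the largest size of a $t$-shattered set. Alon et al. (1997) proved that a class of functions from $N$ points to $[-1,1]$ has entropy
$$H(t)\le C(1+D(ct))\log^2(eN/t),\tag{7}$$
with universal constants.

**Proposition 2.7.** *If $d\ne2$ or $L=1$, then $H(t,\mathcal B_L)\le Ct^{-p_L(d)}\log^C(e/t)$ for $0<t\le1$.*

*Proof.* For $d=1$ the claim follows from Lemma 2.5, since bounded Lipschitz convex functions on an interval have entropy $O(t^{-1/2})$ (Bronshtein, 1976).

Let $d\ge2$ and $L\ge0$. Suppose that $\mathcal B_{L+1}$ $t$-shatters $m\ge2(d+1)$ points, and take $\xi$ from Lemma 2.6. Take half the difference of the functions realizing $q$ and $-q$. Since $\mathcal B_{L+1}$ is convex and symmetric, this shows that the levels may be taken to be zero. Hence
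$$cmt\le t\,\mathbb E|\xi|_1\le\mathbb E\sup_{f\in\mathcal B_{L+1}}\xi(f)=\mathbb E\sup_{g\in\mathcal B_L}|\xi(g_+)|.$$

We chain over $\mathcal B_L$ in the supremum norm, at the radii $s=1,\frac12,\dots,2^{-J}$ with $J=\lceil3\log_2m\rceil$. The first net is $\{0\}$. Let $g_s$ be a net point within $s$ of $g$. The link $(g_s)_+-(g_{2s})_+$ is bounded by $3s$, and it lies in $2(\mathcal U-\mathcal U)$ by Lemma 2.5. There are at most $\exp(2H(s,\mathcal B_L))$ such links. The Gaussian maximal inequality and Lemma 2.6 give
$$mt\le C\sqrt m\sum_s\sqrt{(1+H(s,\mathcal B_L))\min(s,\sqrt\tau)\min(s,\tau)}+Cm^{-2}.\tag{8}$$

For $L=0$ we have $H(s,\mathcal B_0)\le C\log(e/s)$. So (8) gives
$$t\le Cm^{-1/2}\tau^{3/4}\log^2m=Cm^{-1/p_1}\log^2m.$$

Now let $d\ge3$ and $L\ge1$, and suppose the proposition holds for $L$. Then $p:=p_L(d)$ satisfies $1\le2d/(d+3)\le p<2$. Up to logarithms, a term of the sum in (8) is at most $s^{1-p/2}$ if $s\le\tau$, and at most $\tau^{1/2}s^{(1-p)/2}$ if $s\ge\tau$. Both are at most $\tau^{1-p/2}$. Thus, by (4),
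$$t\le Cm^{-1/2-(2-p)/d}\log^Cm=Cm^{-1/p_{L+1}}\log^Cm.$$

In both cases $D(t)\le Ct^{-p_{L+1}}\log^C(e/t)$ for the class $\mathcal B_{L+1}$. Apply (7) on a grid of mesh $t$, which has at most $(C/t)^d$ points. Since the functions are 1-Lipschitz, this gives the proposition for $L+1$. ∎

### 2.4 Proof of Theorem 1.1 and Corollary 1.2

Take all profiles equal to $\chi(4\,\cdot)$, and keep the bumps $B_i$ whose support lies in $\Omega_d$. For large $\Lambda$ their number is of order $\Lambda^d$, and no two are nonzero at the same point. For a sign vector $q$ put
$$F_q:=\sum_iq_iB_i\in\mathcal A(\Lambda).\tag{9}$$
Then $|F_q|\le1$ and $\|F_q\|_{C^\alpha}\le C\Lambda^\alpha$. By the Varshamov–Gilbert lemma, at least $\exp(c\Lambda^d)$ of these functions have pairwise $\|\cdot\|_2$-distance at least $c$.

By Proposition 2.3, $c\Lambda^{-\beta}F_q\in\mathcal B_L$. This proves the lower bound in (a). The upper bound in (a) is Proposition 2.7. The upper bound in (b) is Corollary 2.4 with $\Lambda=cM^{1/(\beta-\alpha)}$. The lower bound in (b) follows from the next lemma, with $\Lambda$ of order $(M\log^{C_0}M)^{1/(\beta-\alpha)}$.

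**Lemma 2.8.** *Let $d\ne2$ or $L=1$, and let $0<\alpha<\beta=\beta_L(d)$. There are constants $c_0,C_0$ such that for large $\Lambda$ and $b:=\Lambda^{-\alpha}$, some $g\in\mathcal H(\alpha,d)$ with $|g|\le b$ satisfies*
$$\|g-[f]_b\|_2\ge c_0b\quad\text{whenever}\quad\|f\|_{(L)}\le\Lambda^{\beta-\alpha}\log^{-C_0}\Lambda.$$

*Proof.* Suitable multiples $cbF_q$ give $\exp(c\Lambda^d)$ elements of $\mathcal H(\alpha,d)$ that are bounded by $b$ and pairwise $5c_0b$ apart. Suppose the conclusion fails for each of them. Clipping is a contraction, so the ball of the stated radius then contains $\exp(c\Lambda^d)$ functions that are pairwise $3c_0b$ apart. Rescaling and Proposition 2.7 give
$$c\Lambda^d\le H(c_0\Lambda^{-\beta}\log^{C_0}\Lambda,\mathcal B_L)\le C\Lambda^d(\log\Lambda)^{C-C_0d/\beta}.$$
This is false for large $C_0$ and $\Lambda$. ∎

For Corollary 1.2, the sum in Corollary 2.4 at depth $L+1$ stays bounded as $\Lambda\to\infty$. Since $\mathcal B_{L+1}$ is closed, $\|g\|_{(L+1)}<\infty$. If $\|\cdot\|_{(L)}$ were finite on all of $C^\alpha$, Baire's theorem would give $\mathcal H(\alpha,d)\subset M\mathcal B_L$ for some $M$. This contradicts Theorem 1.1(b). ∎

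## 3 Application to penalized least squares

### 3.1 An oracle inequality

Write $\langle\cdot,\cdot\rangle_n$ for the inner product of $\|\cdot\|_n$. By convexity, the minimizer in (1) satisfies
$$\langle Y-\hat f,f-\hat f\rangle_n\le\lambda\big(\|f\|_{(L)}-\|\hat f\|_{(L)}\big)\quad\text{for all }f.\tag{10}$$
The following is the non-adaptive bound of Ortelli and van de Geer (2021, Theorem 2.2), in a form that also controls the norm of the estimator.

**Theorem 3.1.** *Suppose that $\langle\epsilon,g\rangle_n\le\kappa\|g\|_n+\frac\lambda2\|g\|_{(L)}$ for all $g$. Then for all $f$,*
$$\|\hat f-f^0\|_n^2+\lambda\|\hat f\|_{(L)}\le\|f-f^0\|_n^2+3\lambda\|f\|_{(L)}+\kappa^2.$$

*Proof.* Inequality (10) is equivalent to
$$\|\hat f-f^0\|_n^2+\|\hat f-f\|_n^2\le\|f-f^0\|_n^2+2\langle\epsilon,\hat f-f\rangle_n+2\lambda\big(\|f\|_{(L)}-\|\hat f\|_{(L)}\big).$$
Insert the assumption. Then use the triangle inequality and $2\kappa y\le\kappa^2+y^2$. ∎

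We need two standard consequences of entropy bounds.

**Lemma 3.2.** *Let $d\ne2$ or $L=1$, and let $0<t\le1$ and $n\ge5$. Put $\kappa(t):=Ct^{-p_L(d)/2}n^{-1/2}\log^C(n/t)$ for a suitable $C\ge1$. With probability at least $1-1/n$,*
$$\langle\epsilon,g\rangle_n\le\kappa(t)\big(\|g\|_n+t\|g\|_{(L)}\big)\quad\text{for all }g.$$

**Lemma 3.3.** *Let $\mathcal G$ be a class of functions bounded by $b$, and let $t>0$. With probability at least $1-1/n$,*
$$\sup_{g\in\mathcal G}\big|\|g\|_n-\|g\|_P\big|\le2t+3b\sqrt{\big(H(t,\mathcal G)+\log(2n)\big)/n}.$$

*Proofs.* See Appendix B. ∎

### 3.2 Proof of Theorem 1.3

Write $\beta=\beta_L(d)$ and $\beta'=\beta_L(r)$, so that $d^*=p_L(d)\beta'$. Put
$$\Lambda:=n^{1/(2\alpha+d^*)},\qquad t:=\Lambda^{-\beta'},\qquad\kappa:=\kappa(t),\qquad\lambda_n:=2t\kappa.$$
Then $\rho_n=\Lambda^{-2\alpha}=\Lambda^{d^*}/n$ and $\Lambda^{-\alpha}\le\kappa\le\Lambda^{-\alpha}\log^Cn$. On the event of Lemma 3.2, Theorem 3.1 applies simultaneously to all $\lambda\ge\lambda_n$.

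**The upper bound.** Let $f^0=g\circ A$, and take $f=g_\Lambda\circ A$ with $g_\Lambda$ from Corollary 2.4 in dimension $r$. By (5), $\|f\|_{(L)}\le C\Lambda^{\beta'-\alpha}$. Theorem 3.1 gives
$$\|\hat f-f^0\|_n^2\le\rho_n\log^Cn,\qquad\|\hat f\|_{(L)}\le M:=\Lambda^{\beta'-\alpha}\log^Cn.$$
The class $\{[f]_1-f^0:\|f\|_{(L)}\le M\}$ is bounded by 2. By Proposition 2.7, its entropy at radius $\Lambda^{-\alpha}$ is at most $\Lambda^{d^*}\log^Cn=n\rho_n\log^Cn$. Since $|f^0|\le1$, clipping does not increase the error. Lemma 3.3 now gives (a).

**The lower bound for large $\lambda$.** Take $g$ from Lemma 2.8 in dimension $r$, with $b=\Lambda^{-\alpha}$, and put $f^0(x):=g(x_1,\dots,x_r)$. Let
$$\lambda^\circ:=\Lambda^{-\alpha-\beta'}\log^{C_1}n.$$
If $C_1$ is large enough, then $\lambda^\circ\ge\lambda_n$, and Theorem 3.1 with $f=0$ gives, for all $\lambda\ge\lambda^\circ$,
$$\|\hat f_\lambda\|_{(L)}\le\frac{b^2+\kappa^2}{\lambda^\circ}\le M':=\Lambda^{\beta'-\alpha}\log^{-C_0}\Lambda.$$

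Let $\|f\|_{(L)}\le M'$. By (5), fixing the last $d-r$ coordinates of $f$ gives an $r$-variate function of norm at most $M'$. Lemma 2.8 and Fubini's theorem yield $\|[f]_b-f^0\|_P\ge c_0b$.

The functions $[f]_b-f^0$ are bounded by $2b$. Their entropy at radius $c_0b/4$ is at most $\Lambda^{d^*}\log^Cn=o(n)$. By Lemma 3.3, with probability tending to one, all $\lambda\ge\lambda^\circ$ satisfy
$$\|\hat f_\lambda-f^0\|_n\ge\|[\hat f_\lambda]_b-f^0\|_n\ge c_0\Lambda^{-\alpha}/4.$$

**The lower bound for small $\lambda$.** Here we interpolate the signs of local averages of the noise. Define $\Gamma$ by $\Gamma^d=\Lambda^{d^*}\log^{-C_2}n$, and take the $d$-variate bumps of (9) at resolution $\Gamma$. Put
$$Z_i:=\langle\epsilon,B_i\rangle_n,\qquad u:=\sum_i\operatorname{sign}(Z_i)B_i.$$
Then $\|u\|_n\le1$, and $\|u\|_{(L)}\le C\Gamma^\beta$ by Proposition 2.3.

Each $B_i$ equals 1 on a cube of probability $(4\Gamma)^{-d}$, and $n/\Gamma^d$ grows polynomially. By Chernoff's bound, $\min_i\|B_i\|_n^2\ge c\Gamma^{-d}$ with probability tending to one. Given the design, the $Z_i$ are independent centered Gaussians with variances $\|B_i\|_n^2/n$. So, with probability tending to one,
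$$\langle\epsilon,u\rangle_n=\sum_i|Z_i|\ge c\sqrt{\Gamma^d/n}=c\Lambda^{-\alpha}\log^{-C_2/2}n.$$

Inequality (10) with $f=\hat f+u$ gives $\langle Y-\hat f,u\rangle_n\le\lambda\|u\|_{(L)}$. Since $d^*\beta/d=\beta'$, every $\lambda\le\lambda^\circ$ satisfies
$$\|\hat f_\lambda-f^0\|_n\ge\langle\epsilon,u\rangle_n-\lambda^\circ\|u\|_{(L)}\ge\Lambda^{-\alpha}\Big(c(\log n)^{-C_2/2}-C(\log n)^{C_1-C_2\beta/d}\Big).$$
Because $\beta/d>1/2$, the first term dominates when $C_2$ is large. This proves (b). ∎

### 3.3 Proof of Theorem 1.5

In this proof, constants depend only on $r$ and $\alpha$. Condition on the design and put $S_L:=\sup_{f\in\mathcal B_L}\langle\epsilon,f\rangle_n$. By symmetry, the fact that $0\in\mathcal B_{L-1}$, and the Sudakov–Fernique inequality,
$$\mathbb ES_L\le2\,\mathbb E\sup_{g\in\mathcal B_{L-1}}\langle\epsilon,g_+\rangle_n\le2\,\mathbb ES_{L-1}.$$
The set $\mathcal B_0$ has $2d+2$ extreme points, so $\mathbb ES_L\le2^L\sqrt{2\log(2d+2)/n}$. Gaussian concentration then gives $S_L\le\lambda/2$ with probability at least $1-1/n$. On this event, Theorem 3.1 holds with $\kappa=0$.

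Take $\Lambda:=(n/\log(2d))^{1/(2\alpha+r)}\in[1,n]$. Since $r\ge5$, (3) gives $\beta_L(r)-r/2\le2/\log n$, so $\Lambda^{\beta_L(r)}\le e^2\Lambda^{r/2}$. Also $C^L\le C(\log n)^{5\log C}$. Corollary 2.4 in dimension $r$ and (5) therefore give a function $f$ with
$$\|f-f^0\|_\infty\le C\Lambda^{-\alpha},\qquad\|f\|_{(L)}\le C(\log n)^C\Lambda^{r/2-\alpha}.$$
As $\lambda\le C(\log n)^C\Lambda^{-\alpha-r/2}$, Theorem 3.1 yields
$$\|\hat f-f^0\|_n^2+\lambda\|\hat f\|_{(L)}\le V:=C(\log n)^C\Lambda^{-2\alpha}.$$

It remains to bound the error under $P$. The loss $y\mapsto([y]_1-f^0(x))^2$ is 4-Lipschitz and takes values in $[0,4]$. The Rademacher average of $\mathcal B_L$ is at most $\sqrt{\pi/2}\,\mathbb ES_L\le\lambda$. By symmetrization, contraction and the bounded differences inequality, with probability at least $1-1/n$,
$$\sup_{\|f\|_{(L)}\le V/\lambda}\Big(\|[f]_1-f^0\|_P^2-\|[f]_1-f^0\|_n^2\Big)\le8V+3\sqrt{\log n/n}.$$
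The last term is at most $CV$, because $2\alpha/(2\alpha+r)\le1/2$. ∎

## 4 Conclusion

One exponent describes the entropy, the approximation power and the prediction error of the path norm at each depth. The same scale appears in both directions of the proof. At resolution $\Lambda$, an oscillating factor costs $\Lambda^2$ per unit of amplitude, so one more layer can modulate any function of amplitude $\Lambda^{-2}$ at bounded cost. Conversely, second order total variation stays bounded at every depth, and this prevents any better use of the layer.

Some questions remain open. We have not optimized the logarithmic factors. For $d=2$ and $L\ge2$ we have only one side of each bound, and we do not claim that (2) is the right exponent there. The lower bound in Theorem 1.3 concerns the error at the design points. Products of Frobenius norms are covered only for two hidden layers. Finally, although (1) is a convex problem, our results do not address the cost of solving it.

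## Appendix A: Proofs for Section 2

### A.1 Proof of Lemma 2.1

(i) Taylor's formula gives
$$u(g)=u(-T)+u'(-T)(g+T)_++\int_{-T}^Tu''(y)(g-y)_+\,dy.\tag{11}$$
We have $\|(g-y)_+\|_{(L+1)}\le\|g\|_{(L)}+T$ for $|y|\le T$. Since $\mathcal B_{L+1}$ is closed and convex, the norm can be taken inside the integral.

(ii) For independent random signs $\sigma_0,\dots,\sigma_d$,
$$g_0\cdots g_d=\frac1{(d+1)!}\,\mathbb E\Big[\sigma_0\cdots\sigma_d\Big(\sum_\nu\sigma_\nu g_\nu\Big)^{d+1}\Big].$$
Apply (i) with $u(y)=y^{d+1}$ and $T=d+1$.

(iii) Fourier inversion in polar coordinates gives $F(x)=\int_{S^{d-1}}u_\omega(\omega\cdot x)\,d\omega$, where
$$u_\omega(y)=(2\pi)^{-d}\operatorname{Re}\int_0^\infty\hat F(\varrho\omega)\varrho^{d-1}e^{i\varrho y}\,d\varrho.$$
By Plancherel's theorem,
$$\int\|u_\omega\|_{W^{2,2}(\mathbb R)}^2\,d\omega\le C\int|\hat F(z)|^2|z|^{d-1}(1+|z|^4)\,dz\le C\|F\|_{W^{(d+3)/2,2}}^2.$$
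Part (i), with $L=0$ and $T=\sqrt d$, bounds the norm of $x\mapsto u_\omega(\omega\cdot x)$ by $C\|u_\omega\|_{W^{2,2}}$. Integrate over $\omega$ and use the Cauchy–Schwarz inequality. ∎

### A.2 Proof of Lemma 2.6

*Step 1: second differences on scattered points.* Any $d+2$ points are affinely dependent. So for each index set $I$ of size $d+2$ we can fix $z^I\in\mathbb R^m$, supported on $I$, with
$$\sum_iz_i^I=0,\qquad\sum_iz_i^Ix_i=0,\qquad|z^I|_1=2.$$
The positive and negative parts of $z^I$ are probability vectors with a common barycenter $\bar x_I$. Define the linear functionals
$$D_If:=\sum_iz_i^If(x_i),\qquad J_If:=\sum_i|z_i^I|f(x_i)-2f(\bar x_I).$$
For convex $u$, $D_Iu$ is the difference of two nonnegative Jensen gaps, and $J_Iu$ is their sum. Hence $|D_Iu|\le J_Iu$.

*Step 2: groups for one convex function.* Put $k:=\lfloor(m/(2d+2))^{1/d}\rfloor\ge1$ and $\eta:=4\sqrt d/k$, so that $\eta\le C\sqrt\tau$. Call a family of at least $m/(2d+4)$ disjoint index sets a *packing* if each set has size $d+2$ and indexes points of Euclidean diameter at most $\eta$. We claim that for every $u\in\mathcal U$ some packing $\mathcal P$ satisfies
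$$\sum_{I\in\mathcal P}J_Iu\le m\eta^2.\tag{12}$$

Choose subgradients $s_i$ of $u$ at $x_i$ with $|s_i|_1\le1$. The points $x_i+s_i$ lie in $[-2,2]^d$. Cut this cube into $k^d$ cubes of diameter $\eta$, and within each one form as many disjoint groups of $d+2$ indices as possible. At most $(d+1)k^d\le m/2$ indices are left over.

For $i,j$ in the same group,
$$|x_i-x_j|_2^2+2\langle x_i-x_j,s_i-s_j\rangle\le\eta^2,$$
and the inner product is nonnegative by convexity. So the groups form a packing. Moreover,
$$0\le u(x_i)-u(x_j)-\langle s_j,x_i-x_j\rangle\le\langle s_i-s_j,x_i-x_j\rangle\le\eta^2/2.$$
Subtract from $u$ its supporting affine function at $x_j$. This does not change $J_Iu$. The resulting function is nonnegative everywhere and at most $\eta^2/2$ at the points of the group. Thus $J_Iu\le\eta^2$, which proves (12).

*Step 3: one random packing for all convex functions.* There are finitely many packings. The vectors $(\sum_{I\in\mathcal P}J_Iu)_{\mathcal P}$, $u\in\mathcal U$, form a convex set. By (12), this set does not meet the open orthant in which all coordinates exceed $m\eta^2$. A separating hyperplane therefore gives a probability distribution on packings such that, with $\pi_I:=\mathbb P(I\in\mathcal P)$,
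$$\sum_I\pi_IJ_Iu\le m\eta^2\quad\text{for all }u\in\mathcal U.\tag{13}$$
Also $m/(2d+4)\le\sum_I\pi_I\le m$, and $\sum_{I\ni i}\pi_I\le1$ for each $i$.

*Step 4: the Gaussian vector.* Let $\xi:=\sum_I\sqrt{\pi_I}\,N_Iz^I$, with independent standard normal variables $N_I$. Since $|z_i^I|\le1$, the variances $v_i$ of the coordinates $\xi_i$ are at most 1. Furthermore,
$$\sum_iv_i=\sum_I\pi_I|z^I|_2^2\ge\frac4{d+2}\sum_I\pi_I\ge cm.$$
As $v_i\le\sqrt{v_i}\le1$, we obtain $cm\le\mathbb E|\xi|_1\le m$.

Finally,
$$\mathbb E\,\xi(f)^2=\sum_I\pi_I(D_If)^2\le\max_{I:\pi_I>0}|D_If|\cdot\sum_I\pi_I|D_If|.$$
A function $f\in2(\mathcal U-\mathcal U)$ is 4-Lipschitz, so the maximum is at most $\min(2\|f\|_\infty,4\eta)$. By Step 1 and (13), the sum is at most $m\min(2\|f\|_\infty,4\eta^2)$. ∎

### A.3 Proof of Remark 1.1

Write $\tilde x=(x,1)$. Let $\mathcal F$ be the closure of the set of networks
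$$x\mapsto a^\top\big(W_2(W_1\tilde x)_+\big)_+,\qquad|a|_2\|W_2\|_F\|W_1\|_F\le1.$$
By the Cauchy–Schwarz inequality, $\mathcal F\subset\sqrt{d+1}\,\mathcal B_2$. This transfers the upper bound in Theorem 1.1(a) and the lower bound in (b).

For the other two bounds, put $T=\sqrt d$. Let $\mu$ be the equal mixture of five laws on affine functions. One is the point mass at the constant 1. The other four are the laws of $\omega\cdot x-y$, where $\omega$ is uniform on the sphere or on the coordinate vectors, and $y$ is uniform on $[-T,T]$ or equal to $-T$. Let
$$\mathcal K:=\Big\{\int v(\theta)\,\theta_+\,d\mu(\theta):\int v^2\,d\mu\le1\Big\}.$$
Formula (11) and the proof of Lemma 2.1(iii) bound the squared integrals of the coefficients. Hence, for $L=1$, the bounds for $1$, $g$ and $\psi_\nu$ in the proof of Proposition 2.3 hold with $\mathcal K$ in place of $\mathcal B_1$. It follows that Proposition 2.3 (for $\Lambda\ge1$) and Corollary 2.4 hold for $L=2$ with $\mathcal B_2$ replaced by $\overline{\operatorname{absconv}}\{h_+:h\in\mathcal K\}$.

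It remains to show that this hull lies in $C\mathcal F$. Take a finite sum $\sum_j\gamma_j(h_j)_+$ with $\sum_j|\gamma_j|\le1$, where $h_j\in\mathcal K$ has coefficient function $v_j$. Draw $\theta_1,\dots,\theta_m$ independently from $\mu$. Let the rows of $W_1$ be the coefficient vectors of $\theta_k/\sqrt m$, and put
$$(W_2)_{jk}=\sqrt{|\gamma_j|/m}\;v_j(\theta_k),\qquad a_j=\operatorname{sign}(\gamma_j)\sqrt{|\gamma_j|}.$$
Then $\|W_1\|_F\le C$ and $|a|_2\le1$. By the law of large numbers, $\limsup_m\|W_2\|_F\le1$, and the networks converge uniformly to the given sum almost surely. ∎

## Appendix B: Proofs for Section 3

### B.1 Proof of Lemma 3.2

Condition on the design. By homogeneity we may take $\|g\|_{(L)}=1$. Choose nets of $\mathcal B_L$ at the radii $s=t2^{-j}$, $0\le j\le J:=\lceil\log_2n\rceil$, and let $g_s$ be a net point within $s$ of $g$. Put
$$x_s:=2H(s,\mathcal B_L)+\log(2n(J+1)).$$
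For a fixed $v$, the variable $\langle\epsilon,v\rangle_n$ is centered Gaussian with variance $\|v\|_n^2/n$. By a union bound, with probability at least $1-1/(2n)$, for all $g$ and all these radii $s<t$,
$$\langle\epsilon,g_t\rangle_n\le(\|g\|_n+t)\sqrt{2x_t/n},\qquad\langle\epsilon,g_s-g_{2s}\rangle_n\le3s\sqrt{2x_s/n}.$$
Write $p=p_L(d)$. By Proposition 2.7 and $p<2$, we have $s\sqrt{x_s}\le Ct^{1-p/2}\log^C(n/t)$ for each radius $s$.

Also $\|\epsilon\|_n\le2$ with probability at least $1-e^{-n/2}\ge1-1/(2n)$. On that event, the remainder after the last net contributes at most $2t/n$. Summing these bounds proves the lemma. ∎

### B.2 Proof of Lemma 3.3

For fixed $g$ and $x>0$, Bernstein's inequality gives, with probability at least $1-2e^{-x}$,
$$\big|\|g\|_n^2-\|g\|_P^2\big|\le b\|g\|_P\sqrt{2x/n}+b^2x/n.$$
If $\|g\|_P\ge b\sqrt{x/n}$, divide by $\|g\|_n+\|g\|_P$. Otherwise both norms are at most $2b\sqrt{x/n}$. In either case,
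$$\big|\|g\|_n-\|g\|_P\big|\le3b\sqrt{x/n}.$$
Apply this to a $t$-net of $\mathcal G$ with $x=H(t,\mathcal G)+\log(2n)$. Passing from a net point to a function within $t$ of it changes each norm by at most $t$. ∎
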